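# The Gutzwiller trace formula at Anosov energy levels, up to times of order $1/\hbar$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ioos proved a Gutzwiller trace formula for Kostant–Souriau operators on closed prequantized symplectic manifolds, on a fixed time interval. At an Anosov energy level we prove a remainder estimate that is uniform over all times. For smooth data the formula then holds to any order up to times $A\log p$, for every $A$. For real-analytic Kähler data it holds with an exponentially small error up to times $cp$. With two degrees of freedom, this is a fixed fraction of the Heisenberg time.

## 1. Introduction

### Setting

We follow Ioos [Io]. Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$, with a compatible almost complex structure and a Hermitian line bundle $(L,\nabla)$ of curvature $-2\pi i\omega$. For large $p$, let $\mathcal H_p\subset C^\infty(X,L^p)$ be the space of almost holomorphic sections and $P$ the orthogonal projection onto it. In the Kähler case these are the holomorphic sections. Put $h=1/(2\pi p)$.

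Let $f\in C^\infty(X,\mathbb R)$, define $\xi$ by $\omega(\xi,\cdot)=-df$, and let $\varphi_t$ be its flow. The Kostant–Souriau operator is
$$Q=P(f-ih\nabla_\xi)P .$$
Our $\xi$ is the opposite of the vector field in [Io], and $Q$ generates the evolution of [Io, Lemma 3.1].

Fix a regular value $E$ of $f$. Put $\Sigma=f^{-1}(E)$ and $U_t=e^{-it(Q-E)/h}P$. With $\hat g(\zeta)=\int g(t)e^{-i\zeta t}dt$, the trace studied in [Io] is
$$\mathcal Z_p(g)=\operatorname{Tr}_{\mathcal H_p}\hat g\Big(\frac{Q-E}{h}\Big)=\int g(t)\operatorname{Tr}U_t\,dt .$$

A *closed orbit* $\gamma$ is a periodic trajectory in $\Sigma$ together with a nonzero integer multiple $T_\gamma$ of its primitive period $T_\gamma^\#$. The holonomy of $L$ along it is $\operatorname{Hol}(\gamma)\in S^1$.

We assume throughout that **the flow on $\Sigma$ is Anosov**. We speak of the **analytic case** if moreover $X$ is Kähler and $\omega,f$ are real-analytic.

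### Previous results

* **Fixed time.** Ioos [Io, Theorem 1.2] expands $\mathcal Z_p(g)$ for a fixed $g\in C_c^\infty$, under a non-degeneracy hypothesis. Borthwick, Paul and Uribe [BPU] had treated Toeplitz operators on Kähler manifolds. The kernel asymptotics of Charles and Le Floch [CL] also concern bounded times.
* **Small logarithmic times.** For hyperbolic flows on cotangent bundles, trace formulas up to time $c|\log h|$, with $c$ small, are due to Jakobson, Polterovich and Toth [JPT], Schenck [Sc], and most recently Moy [Mo], who treats general Anosov levels.
* **All logarithmic times, for torus maps.** Faure [Fa] reaches $A|\log h|$ for every $A$, for quantized Anosov maps of $\mathbb T^2$.

Formulas valid for all times exist for exactly solvable models, such as Selberg's. Faure and Tsujii [FT] obtain one for a special quantization of Anosov maps, defined through a transfer operator. Outside such cases I know of no result beyond logarithmic times.

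### Results

Call $g\in C^\infty(\mathbb R)$ a *test function* if $e^{A|t|}g^{(l)}(t)$ is bounded for all $A$ and $l$. Call a sequence of constants $K_l$ *admissible* if it is finite and, in the analytic case, satisfies $K_l\le K^{l+1}$ for some $K$.

**Theorem 1.** There are constants $\beta,C>0$, admissible constants $K_l$, and polynomials $b_{0,k}$ and $b_{\gamma,k}$ of degree at most $2k$, all independent of $p$, with
$$|b_{\gamma,k}(\zeta)|\le K_k\,e^{C|T_\gamma|}(k+|\zeta|^2)^k ,$$
such that the following holds. Put
$$S_M(g)=\sum_{k<M+n-1}h^{k+1-n}\big(b_{0,k}(-i\partial_t)g\big)(0)+\sum_\gamma \operatorname{Hol}(\gamma)^p\sum_{k<M}h^k\big(b_{\gamma,k}(-i\partial_t)g\big)(T_\gamma).$$
For every test function $g$, every $M\ge1$ and every $p\ge p_0$, the sum converges absolutely and
$$|\mathcal Z_p(g)-S_M(g)|\le K_M\,h^M\int_{|\operatorname{Im}\zeta|=\beta}(M+|\zeta|^2)^{M+n}\,|\hat g(\zeta)|\,|d\zeta| .\tag{1}$$

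The essential points are that $\beta$ does not depend on $M$, and that in the analytic case $K_M$ grows only exponentially.

The sum $S_M$ is the usual truncated Gutzwiller series. Indeed, a finite sum $\sum c_\alpha\alpha^p$ over distinct $\alpha\in S^1$ tends to $0$ only if every $c_\alpha$ vanishes. So the terms of $S_M$, grouped by period and holonomy, are determined by the asymptotics for fixed $g\in C_c^\infty$. They therefore coincide with those of [Io], including his explicit leading coefficients, whenever his theorem applies. His hypotheses force the periods to be locally constant in the energy, which we do not require.

**Corollary 2 (smooth data).** If $\operatorname{supp}g\subset[-T,T]$, then
$$|\mathcal Z_p(g)-S_M(g)|\le C_M\,e^{\beta T}p^{-M}\|g\|_{C^{2M+2n+2}} .$$
Thus for every $A$ and $T\le A\log p$, the error is $O(p^{\beta A-M})$ with $M$ arbitrary.

*Proof.* On the two lines, $|\zeta|^l|\hat g(\zeta)|\le Ce^{\beta T}\|g^{(l)}\|_\infty$. ∎

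**Corollary 3 (analytic data).** Let $\nu$ be any complex measure on $[-T,T]$ of total variation at most $1$, possibly depending on $p$. In the analytic case there are $c,c_1>0$ such that, for $p$ large:

(a) If $g=\nu*e^{-t^2/2}$, $\;T\le cp$ and $M=\lfloor c_1p\rfloor$, then
$$|\mathcal Z_p(g)-S_M(g)|\le e^{-cp}.$$

(b) If $g=\nu*g_0$, with $g_0$ a fixed compactly supported Gevrey function of order $s>1$, the same holds with $p^{1/(2s)}$ in place of $p$ in the bounds on $T$, $M$ and the error. The constants then depend on $g_0$.

*Proof.* In (a), $|\hat g(\zeta)|\le Ce^{\beta T-(\operatorname{Re}\zeta)^2/2}$ on the two lines. So the right side of (1) is at most $e^{\beta T}(C'M/p)^M$. Take $c_1=1/(eC')$ and $c$ small. In (b), $|\hat g(\zeta)|\le Ce^{\beta T-c|\zeta|^{1/s}}$, and the bound becomes $e^{\beta T}(C'M^{2s}/p)^M$. ∎

Taking $\nu=\phi(t/T)\,dt/T$ in (a) resolves the spectrum at scale $h/T\asymp p^{-2}$. The mean level spacing is of order $p^{-n}$. So for $n=2$ the periodic orbits describe the spectrum down to a bounded number of level spacings. The constant $c$ is small, and we make no claim at the Heisenberg time itself.

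Analytic examples with $n=2$ exist. Take $X=S\times\bar S$ with $S$ a closed hyperbolic surface. The diagonal is Lagrangian, so it has a neighbourhood modelled on $T^*S$. Let $f_0$ equal the kinetic energy near the diagonal and be positive elsewhere. Its small positive levels are Anosov, and each of them stays Anosov when $f_0$ is replaced by a close enough analytic approximation.

### Method

We write the resolvent as a geometric series of short-time propagators and sort the resulting paths by shadowing. The difficulty for flows lies in two neutral directions: the energy and the flow itself. A Gaussian energy filter at each step confines the first. To confine the second, we let the duration of each step depend on its starting point, like a stopping time. Each orbit then contributes a Laplace integral that is coercive uniformly in the period.

The localization near orbits follows the spirit of [Fa]. The stopping times are related to the transfer operators of Bogomolny [Bo] and Sjöstrand–Zworski [SZ]. The weights in Section 6 are escape functions, as in Gérard–Sjöstrand [GS].

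## 2. Conventions and the short-time propagator

Put $\varepsilon=\sqrt h$ and
$$\Gamma_l=\Gamma_l(\zeta)=K_l\,(l+|\zeta|^2)^{l/2},$$
where the admissible constants $K_l$ may change from line to line.

Until the last step of Section 7 we fix an integer $R\ge1$ and assume $\operatorname{Im}\zeta=\beta\ge1$ and $|\zeta|\le1/\varepsilon$. In the smooth case we assume $p\ge p_1(\beta,R)$. In the analytic case we assume $p\ge p_1(\beta)$ and $Rh\le c_0$, with $c_0$ small.

The constants $c,C$ **never depend on $\beta,R,\zeta,p$ or the orbit**. The $K_l$ may depend on $\beta$.

A quantity is *negligible* if it is bounded by
$$\eta=h^{-m}\,\Gamma_R(0)\,\varepsilon^R,$$
where $m$ depends only on $n$. We write $A\equiv B$ if $A-B$ is negligible, using the sup norm for kernels. Note that $e^{-c/h}$ is negligible.

For $y$ near $\varphi_tx$, put $Z=\exp_x^{-1}(\varphi_{-t}y)$. The following is the only semiclassical input.

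**Proposition 4.** There are $t_0,r_0>0$ with $d(\varphi_tx,x)\le r_0/2$ for $|t|\le t_0$, and the following smooth objects on $\{|t|\le t_0,\ d(x,y)\le r_0\}$: a nonvanishing section $F_t(y,x)\in L_y\otimes L_x^*$, and functions $A_r(t,y,x,\mathbf Z)$ that are polynomials of parity $r$ in $\mathbf Z\in T_xX$. They satisfy:

1. With $A^R=\sum_{r<R}\varepsilon^rA_r(t,y,x,Z/\varepsilon)$, we have $U_t(y,x)\equiv h^{-n}F_t(y,x)^pA^R$. The right side is read as $0$ when $d(x,y)>r_0$.
2. $|F_t(y,x)|\le e^{-c\,d(y,\varphi_tx)^2}$. At $y=\varphi_tx$, the section $F_t$ equals $e^{-2\pi it(f(x)-E)}$ times parallel transport along the trajectory, and
$$\nabla_{x,y}F=0,\qquad \partial_tF=-2\pi i\,(f(x)-E)F .$$
3. In the analytic case, $F$ and the $A_r$ extend holomorphically to a fixed complex neighbourhood in $(t,y,x)$. There the $A_r$ are independent of $\mathbf Z$, vanish for odd $r$, and satisfy $|A_r|\le\Gamma_r(0)$.

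*Proof. Smooth case.* This is [Io, Lemma 3.1 and Theorem 2.6], applied in the exponential chart at $x$ with $Z'=0$ and $R+1$ terms. These results give a nonzero leading coefficient and
$$F_t(y,x)=e^{-B_{t,x}(Z)}\,\varphi_t^L\circ\tau_Z .$$
Here $B_{t,x}$ is a quadratic form with positive definite real part, and $\tau_Z$ is radial parallel transport. The lift $\varphi_t^L$ is parallel transport times $e^{-2\pi it(f-E)}$. Since $\varphi_t^L$ preserves $\nabla$, property 2 follows.

*Analytic case.* Analytic parametrices are constructed in [DZ] and [DL, §4]. We give a derivation that shows the joint analyticity in $t$. A *classical analytic symbol* is a series $\sum h^k\alpha_k$ with $|\alpha_k|\le K^{k+1}k^k$ on a fixed complex neighbourhood, summed up to $k\approx c/h$.

By Tuynman's formula, $Q=P(f+hf_1)P$, with $f_1$ a constant multiple of $\Delta f$. By [RSV, De, Ch], the kernels of $P$ and $Q$ are $O(e^{-c/h})$ away from the diagonal. Near the diagonal, in a holomorphic frame, they equal $h^{-n}e^{\psi_0(y,\bar x)/h}$ times classical analytic symbols, up to errors of norm $O(e^{-c/h})$. Here $\psi_0$ is the polarized Kähler potential. By the Kuranishi change of variables, $Q$ thus acts on local holomorphic sections as a classical analytic pseudodifferential operator.

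We solve
$$(-ih\partial_t+Q-E)\big(e^{\psi(t,y,\bar x)/h}\alpha(t,y,\bar x;h)\big)=0,$$
with the phase and symbol of $P$ as data on the non-characteristic hypersurface $t=0$. The Cauchy–Kovalevskaya theorem solves the eikonal equation. The analytic WKB theorem [Sj, Théorème 9.3] states that the transport equations of such a problem have a classical analytic solution, jointly in all variables. The local solutions glue by uniqueness.

Fix any small $r_0$. For $t$ small, the resulting kernel is exponentially small on $r_0/2\le d(x,y)\le2r_0$, by continuity from $t=0$. After a cutoff, it satisfies the equation and the initial condition up to $O(e^{-c/h})$. Duhamel's formula and the bound $|U_t(y,x)|\le Ch^{-n}$ show that it equals $U_t+O(e^{-c/h})$.

Now compare with the smooth expansion at $Z=\varepsilon\mathbf Z$. Both leading coefficients are nonzero. So $(F^{\rm an}/F^{\rm sm})^p$ converges, locally uniformly in $\mathbf Z$, to a nonzero limit independent of $\mathbf Z$. This forces $F^{\rm an}=F^{\rm sm}(1+O(|Z|^3))$. Property 2 follows after shrinking $r_0$ and then $t_0$. Truncating the symbol gives properties 1 and 3. ∎

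Our assumptions on $p$ ensure that $|A^R|\le Ce^{|Z|/\varepsilon}$.

Fix $\tau\le t_0/40$ such that $\Sigma$ has no periodic trajectory of period at most $200\tau$. We shall choose constants
$$\tau\gg\rho_0\gg\rho_1\gg\rho_2\gg\rho_3\gg\delta>0$$
in this order, depending only on the geometry. The constant $\beta$ is chosen last.

## 3. The filtered propagator

Let $\mu(da)=(2\pi h)^{-1/2}e^{-a^2/2h}da$, and define
$$W_s=\int e^{i\zeta(s+a)}U_{s+a}\,\mu(da)=e^{-(Q-E-h\zeta)^2/2h}\,e^{i\zeta s}U_s .$$
Since $P(x,x)\le Ch^{-n}$, for all real $s,t$ we have
$$\|W_s\|\le e^{h\beta^2/2-\beta s},\qquad |W_s(y,x)|\le Ch^{-n}\|W_s\|,\qquad W_sW_t=\int W_{s+t+a}\,\mu(da).\tag{2}$$
Put
$$\Delta_s(y,x)=d(y,\varphi_sx)^2+(f(x)-E)^2 .$$
In the smooth case, extend $F$, $Z$ and the coefficients of the $A_r$ almost analytically in $t$.

**Lemma 5.** Let $\kappa_0>0$ be small and put $\alpha=a-i\kappa_0(f(x)-E)$. For $|s|\le20\tau$ we have $W_s\equiv\widetilde W_s$, where
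$$\widetilde W_s(y,x)=\frac{h^{-n}}{\sqrt{2\pi h}}\int_{|a|\le\rho_1}e^{-\alpha^2/2h}\,F_{s+\alpha}(y,x)^p\,e^{i\zeta(s+\alpha)}A^R(s+\alpha,y,x)\,da .\tag{3}$$
Moreover, with $c$ independent of $\rho_1$,
$$|e^{-\alpha^2/2h}F_{s+\alpha}^p|\le e^{-c(a^2+\Delta_s)/h},\qquad |\widetilde W_s|\le Ce^{-\beta s}h^{-n}e^{-c\Delta_s/h}.\tag{4}$$

*Proof.* The range $|a|>\rho_1$ contributes negligibly to $W_s$. On the rest we insert Proposition 4.

Write $F=e^{2\pi i\Phi}$ in unit frames, so that $F^p=e^{i\Phi/h}$. Put $e=f(x)-E$, $t=s+a$ and $d=d(y,\varphi_tx)$. Property 2 gives $\operatorname{Im}\Phi\ge cd^2$ and $\partial_t\Phi=-e+O(d)$. For $b$ between $0$ and $-\kappa_0e$, it follows that
$$\operatorname{Im}\Phi(t+ib)+\tfrac12\operatorname{Re}(a+ib)^2\ge cd^2+\tfrac12a^2+|be|-C|b|d-Cb^2\ge c'(d^2+a^2+|be|),$$
provided $\kappa_0$ is small. The other factors are bounded by $Ce^{-\beta s}e^{C(d+|a|+|b|)/\varepsilon}$, and the last exponential is absorbed by this Gaussian decay.

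Shift the contour from $b=0$ to $b=-\kappa_0e$. The vertical sides are exponentially small. In the smooth case, Stokes' formula adds an integrand of size $O(h^{-n-2}|b|^\infty e^{-cb^2/h})$, which is $O(h^\infty)$.

On the new contour $|be|=\kappa_0e^2$, and $d(y,\varphi_sx)\le d+C|a|$. This gives (4). ∎

Define the truncated kernel
$$W'_s(y,x)=W_s(y,x)\,\mathbf 1\{|f(x)-E|<\delta,\ d(y,\varphi_sx)<\delta\}.$$
Then $W'_s\equiv W_s\equiv\widetilde W_s$. For $\tau/2\le s\le20\tau$, each of these three kernels $k$ satisfies
$$\sup_x\int|k(y,x)|\,dy+\sup_y\int|k(y,x)|\,dx\le\lambda:=Ce^{-\beta\tau/2}.\tag{5}$$
For $\widetilde W_s$ this follows from (4). For $W_s$ and $W'_s$, use Lemma 5 with one fixed large value of $R$. We take $\beta$ so large that $\lambda<1/2$.

Put $\Theta(t)=\mu((-\infty,t))$ and $\vartheta_s(t)=\mathbf 1_{t>0}-\Theta(t-s)$. For $s>0$,
$$|\vartheta_s(t)|\le e^{-\operatorname{dist}(t,[0,s])^2/2h}.$$
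Define
$$\Pi=\int_\tau^{10\tau}W_t\,dt,\qquad D=\int\vartheta_\tau(t-\tau)W_t\,dt .$$
The last identity in (2) gives
$$(1-W_\tau)\int_\tau^\infty W_t\,dt=D,\qquad (1-W_s)\Pi=\int\big[\vartheta_s(t-\tau)-\vartheta_s(t-10\tau)\big]W_t\,dt .\tag{6}$$
We also use the truncations
$$\Pi'=\int_\tau^{10\tau}W'_t\,dt\equiv\Pi,\qquad D'=\int_{\tau/2}^{3\tau}\vartheta_\tau(t-\tau)W'_t\,dt\equiv D .$$

Our main object is the resolvent trace with short times removed:
$$\mathcal R_+(\zeta):=\int_\tau^\infty\operatorname{Tr}W_t\,dt=\sum_{l\ge0}\operatorname{Tr}(W_\tau^lD)\equiv\sum_{l\ge0}\int_X\big((W'_\tau)^lD'\big)(x,x)\,dx .\tag{7}$$
For the last step, replace the factors one at a time. By (5) the error in the $l$-th term is $O((l+1)\lambda^{l-1}\eta)$, which is summable.

## 4. Decomposition over closed orbits

For any trajectory $\gamma(\theta)=\varphi_\theta(\gamma(0))$ in $\Sigma$, consider the unrolled tube
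$$Y_\gamma(\rho)=\{(\theta,v):\theta\in\mathbb R,\ v\in T_{\gamma(\theta)}X,\ v\perp\xi,\ |v|<\rho\},\qquad \iota(\theta,v)=\exp_{\gamma(\theta)}v .$$
By compactness, for small $\rho$ the map $\iota$ embeds every piece of $\theta$-length $100\tau$, with uniform bounds. In the analytic case it is uniformly analytic. We identify such pieces with their images and pull back $L$ and the volume. A kernel $k$ on $X$ lifts to the tube as $k(\iota y,\iota x)$ when $|\theta(y)-\theta(x)|\le20\tau$, and as $0$ otherwise.

If $x\in Y_\gamma(\rho_0)$, $|t|\le20\tau$ and $d(y,\varphi_tx)<\delta$, then in these coordinates
$$|\theta(y)-\theta(x)-t|+|v(y)|\le C(|v(x)|+\delta)\le\tau/100 .\tag{8}$$
The same estimate holds backwards in time, with the roles of $x$ and $y$ exchanged.

A *step* is a pair $(x,y)$ with $|f(x)-E|<\delta$ and $d(y,\varphi_tx)<\delta$ for some $t\in[\tau/2,10\tau]$. A *chain* is a sequence $(x_j)_{j\in\mathbb Z}$ in $X$ whose consecutive pairs are steps, with times $t_j$. A *lift* of a chain is a sequence of preimages in a tube whose consecutive $\theta$-coordinates differ by at most $20\tau$.

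We use three standard properties of Anosov flows [FH].

* *Shadowing.* A pseudo-orbit with durations in $[\tau/2,10\tau]$ and small enough jumps stays arbitrarily close to a true orbit, after an increasing continuous change of time.
* *Expansivity.* Two orbits that stay close enough for all time, after a continuous change of time, coincide up to a time shift smaller than $\tau$.
* *Counting.* There are at most $Ce^{CT}$ closed orbits with $|T_\gamma|\le T$.

**Lemma 6.** Every chain has a lift to some $Y_\gamma(\rho_3)$. Up to translation of the parameter of $\gamma$, this is its only lift to any tube of radius $\rho_0$.

*Proof.* Projecting the chain to $\Sigma$ gives an $O(\delta)$-pseudo-orbit. For $\delta$ small, an orbit $\gamma$ shadows it at a distance $\rho'\ll\rho_3$. By continuity and local injectivity of $\gamma$, the parameter of $\gamma$ advances by $t_j+O(\rho')$ during the $j$-th step. This gives the lift.

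Consider two lifts, to $Y_\gamma(\rho_0)$ and $Y_{\gamma'}(\rho_0)$, with coordinates $\theta_j$ and $\theta'_j$. By (8), both have increments $t_j+O(\rho_0)$. So $\gamma$ and $\gamma'$ stay $O(\rho_0)$-close under the piecewise affine time change $\theta_j\mapsto\theta_j'$. By expansivity, after a translation we have $\gamma'=\gamma$ and $|\theta_0'-\theta_0|<\tau$. Local injectivity of $\iota$ now identifies the two lifts, one point after another. ∎

Apply uniqueness to a periodic chain and its shift by one period. The lift is then carried to its shift by a translation $\sigma(\theta,v)=(\theta+T,v)$, where $T>0$ is a period of $\gamma$.

Thus chains of period $l+1$ correspond bijectively to pairs consisting of a closed orbit with $T_\gamma>0$ and a path of $l+1$ steps in $Y_\gamma(\rho_3)$ from $x_0$ to $\sigma x_0$, with $0\le\theta(x_0)<T^\#_\gamma$.

Let $\chi$ be the indicator function of $Y_\gamma(\rho_3)$. Rearranging the absolutely convergent expression (7) gives
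$$\mathcal R_+(\zeta)\equiv\sum_{T_\gamma>0}I_\gamma,\qquad I_\gamma=\int_{\substack{x_0\in Y_\gamma(\rho_3)\\0\le\theta(x_0)<T_\gamma^\#}}\ \sum_{l\ge0}\big((\chi W'_\tau)^l\chi D'\big)(\sigma x_0,x_0)\,dx_0 .\tag{9}$$

## 5. Stopping times

The paths in (9) can drift along the orbit. We now remove this drift.

Fix $\gamma$, write $T=T_\gamma>0$ and $Y=Y_\gamma$, and fix $x_0=(\theta_0,v_0)\in Y(\rho_3)$. Put
$$\theta_j=\theta_0+j\tau,\qquad B_j=\{|\theta-\theta_j|<\rho_1,\ |v|<\rho_1\},\qquad s_j(x)=\theta_{j+1}-\theta(x).$$
Let $m_0$ be the Dirac mass at $x_0$, and define
$$m_{j+1}(y)=\mathbf 1_{B_{j+1}}(y)\int W'_{s_j(x)}(y,x)\,m_j(dx),\qquad \Psi_j=\Pi'm_j .$$
By (5), $m_j$ has total variation at most $\lambda^j$.

**Proposition 7.** With $N=\lfloor T/\tau\rfloor-4$,
$$\sum_{l\ge0}\big((\chi W'_\tau)^l\chi D'\big)(\sigma x_0,x_0)=\Psi_N(\sigma x_0)+O\big(\eta\,T\lambda^{T/2\tau}\big).$$

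*Proof.* **Step 1: local identities.** Let $x,y\in Y(\rho_0)$ with $-\tau\le\theta(y)-\theta(x)\le9\tau$. By (8), for $|t|\le20\tau$ the kernel $W_t(y,x)$ is negligible unless $t$ is within $\tau/100$ of $\theta(y)-\theta(x)$. The Gaussian tails of $\vartheta_s$ contribute negligibly, by (2). So (6) gives
$$(\Pi-W_\tau\Pi)(y,x)\equiv D(y,x).\tag{10}$$
If moreover $|s-\tau|\le\rho_1$ and $\theta(y)-\theta(x)\ge5\tau/2$, it gives
$$(\Pi W_s)(y,x)\equiv\Pi(y,x).\tag{11}$$
By (5), both identities remain true with all kernels truncated.

**Step 2: consecutive $\Psi_j$ agree.** We claim that
$$\Psi_{j+1}(y)=\Psi_j(y)+O(\eta\lambda^j)\qquad\text{if } y\in Y(\rho_2),\quad 3\tau\le\theta(y)-\theta_j\le7\tau.\tag{12}$$
For each $x\in B_j$, apply (11) with $s=s_j(x)$:
$$\Pi'(y,x)\equiv\int\Pi'(y,x')\,W'_{s_j(x)}(x',x)\,dx' .$$
Suppose the integrand is nonzero. Using (8) backwards twice gives $|v(x')|+|v(x)|\le C\rho_2$. Using it forwards then gives $|\theta(x')-\theta_{j+1}|\le C\rho_2$. Hence $x'\in B_{j+1}$ automatically. Integrating against $m_j(dx)$ proves (12).

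**Step 3: an approximate Green function.** On $Y(\rho_2)$ define
$$G(y)=\Psi_{j(y)}(y),\qquad j(y)=\max\big(0,\lfloor(\theta(y)-\theta_0)/\tau\rfloor-4\big).$$
It vanishes for $\theta(y)<\theta_0+\tau/2$. We claim that on $Y(\rho_3)$,
$$G=W'_\tau G+D'(\cdot,x_0)+r,\qquad |r(y)|\le\eta\lambda^{j(y)},\tag{13}$$
with $r(y)=0$ for $\theta(y)<\theta_0$.

All terms vanish if $\theta(y)<\theta_0$. Otherwise put $j=j(y)$. The points $y'$ with $W'_\tau(y,y')\ne0$ lie in $Y(\rho_2)$ and satisfy $j-2\le j(y')\le j$. For $j(y')\le k<j$, we have $3\tau\le\theta(y')-\theta_k\le7\tau$. So (12) gives $G(y')=\Psi_j(y')+O(\eta\lambda^j)$, after absorbing $\lambda^{-2}$ into $\eta$. By (10),
$$(G-W'_\tau G)(y)=(D'm_j)(y)+O(\eta\lambda^j).$$
If $j=0$, the main term is $D'(y,x_0)$. If $j\ge1$, then $\theta(y)-\theta_j\ge4\tau$, so both $D'm_j(y)$ and $D'(y,x_0)$ vanish. This proves (13).

**Step 4: iteration.** Each application of $W'_\tau$ moves $\theta$ by $\tau\pm\tau/100$. Iterating (13) therefore gives the finite sum
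$$G(\sigma x_0)=\sum_{l\le2T/\tau}(\chi W'_\tau)^l\chi\big[D'(\cdot,x_0)+W'_\tau(1-\chi)G+r\big](\sigma x_0).$$

The terms containing $(1-\chi)G$ are zero. A nonzero contribution would come from a path of steps in $Y(\rho_0)$, from $x_0$ to $\sigma x_0$, that leaves $Y(\rho_3)$. Extending this path by $\sigma$ would give a lift of a chain contradicting Lemma 6.

The $l$-th term containing $r$ is bounded by $\eta\lambda^{l+\max(0,T/\tau-2l-5)}$, which is $O(\eta\lambda^{T/2\tau})$. Finally, $j(\sigma x_0)=N$. ∎

## 6. Laplace's method, uniformly in the period

From now on, redefine $\theta_{N+1}=\theta_0+T$ and $s_N(x)=\theta_{N+1}-\theta(x)$. Put $x_{N+1}=\sigma x_0$ and $\tau_j=\theta_{j+1}-\theta_j\in[\tau,5\tau]$.

In the time integral defining $\Pi'(x_{N+1},x_N)$, write $t=s_N(x_N)+u$. By (8), only $|u|\le C\rho_1$ contributes. Now replace each $W'$ by $\widetilde W$, one at a time. We use (5) for the first $N$ factors and the sup bound $Ch^{-n}$ for the last. This gives
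$$I_\gamma=\int \widetilde W_{s_N(x_N)+u}(x_{N+1},x_N)\prod_{j<N}\widetilde W_{s_j(x_j)}(x_{j+1},x_j)\,du\,dx_0\cdots dx_N+O\big(\eta\,T^2\lambda^{T/2\tau}\big).\tag{14}$$
Here $x_j\in B_j$ for $1\le j\le N$, and $x_0$ ranges as in (9).

We treat $\theta_0$ as a parameter and write $x_j=\exp_{\gamma(\theta_j)}z_j$. Then $z_{N+1}=z_0=v_0\perp\xi$.

### Coercivity

Consider the $j$-th factor of (14). Write $z=z_j$ and $z'=z_{j+1}$, set $u=0$ if $j<N$, and put $\Delta=\Delta_{s_j(x_j)+u}(x_{j+1},x_j)$.

**Lemma 8.** There is a bounded field $q$ of real quadratic forms on $TX|_\Sigma$ such that, for $(z,z',u)$ in a fixed small ball,
$$q(z')-q(z)\ge c\,(|z|^2+|z'|^2+u^2)-C\Delta .$$

*Proof.* The differential of $x\mapsto\varphi_{s_j(x)}(x)$ at $\gamma(\theta_j)$ is
$$\Lambda z=d\varphi_{\tau_j}z-d\theta(z)\,\xi .$$
The stopping times were chosen so that $\Lambda\xi=0$. Put
$$\Delta^0=|z'-\Lambda z-u\xi|^2+df(z)^2 .$$
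Since $\Delta^0\le C\Delta+C(|z|^2+u^2)^2$, it suffices to prove the inequality with $\Delta^0$ in place of $\Delta$.

Decompose $z=z^++z^-+z^0\xi+z^\perp$ into unstable, stable and flow components and a component normal to $\Sigma$. Then $|z^\perp|\le C\sqrt{\Delta^0}$, and
$$z'=d\varphi_{\tau_j}z^++d\varphi_{\tau_j}z^-+\big(u-d\theta(z^++z^-)\big)\xi+O(\sqrt{\Delta^0}).$$
Either $u=0$ or $z'\perp\xi$. In both cases,
$$|z'|^2+u^2\le C(|z^+|^2+|z^-|^2+\Delta^0).\tag{15}$$

Define
$$q_0(z)=\int_0^\infty\big(|d\varphi_{-t}z^+|^2-|d\varphi_tz^-|^2\big)\,dt .$$
Applying $d\varphi_{\tau_j}$ to $z^++z^-$ increases $q_0$ by $\int_0^{\tau_j}(|d\varphi_tz^+|^2+|d\varphi_tz^-|^2)\,dt$. Hence
$$q_0(z')-q_0(z)\ge c(|z^+|^2+|z^-|^2)-C\Delta^0 .$$
Take $q(z)=q_0(z)-c_2(z^0)^2$ with $c_2>0$ small. By (15),
$$q(z')-q(z)\ge\tfrac c2(|z^+|^2+|z^-|^2)+c_2(z^0)^2-C\Delta^0 .$$
Using (15) again, together with the bound on $z^\perp$, proves the lemma. ∎

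Multiply the $j$-th factor of (14) by $e^{-\kappa(q(z_{j+1})-q(z_j))/h}$, with $\kappa>0$ small. The product of these weights is $1$.

Trivialize $L$ near each $\gamma(\theta_j)$ by parallel transport along $\gamma$ and then along rays. Closing the loop produces the factor $\operatorname{Hol}(\gamma)^p$. We also extract $\prod_je^{i\zeta\tau_j}=e^{i\zeta T}$.

Now insert (3). Let $w=(z_j,z_{j+1},a_j)$, with $u$ appended when $j=N$, and absorb the volume density of $x_j$ and the constant $(2\pi)^{-1/2}$ into the amplitude. The $j$-th factor becomes $h^{-n-1/2}$ times
$$\mathbf 1_\Omega(w)\,e^{-\psi(w)/h+i\zeta s(w)}\sum_{r<R}\varepsilon^rA_r\big(w,Z(w)/\varepsilon\big).\tag{16}$$
The set $\Omega$ lies between the balls of radii $c\rho_3$ and $C\rho_1$. Moreover,
$$s(0)=0,\qquad Z(0)=0,\qquad\psi(0)=0,\qquad d\psi(0)=0,\qquad\operatorname{Re}\psi(w)\ge c|w|^2 .\tag{17}$$
The vanishing of $\psi$ and $d\psi$ comes from property 2 of Proposition 4. The inequality holds on a fixed ball, by (4) and Lemma 8. All these functions are bounded in $C^\infty$, uniformly in $\gamma,\theta_0,j$. In the analytic case they are uniformly analytic.

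### Expansion of one factor

Let $k(\mathbf w)$ be the function (16) evaluated at $w=\varepsilon\mathbf w$. With $c$ as in (17), put $\|k\|=\sup e^{c|\mathbf w|^2/8}|k(\mathbf w)|$.

**Lemma 9.** There are functions $k_l(\mathbf w)$, independent of $\varepsilon$ and $R$, of parity $l$ in $\mathbf w$ and polynomial of degree at most $l$ in $\zeta$, such that
$$\|k_l\|\le\Gamma_l,\qquad\Big\|k-\sum_{l'<l}\varepsilon^{l'}k_{l'}\Big\|\le\Gamma_l\,\varepsilon^l\qquad(0\le l\le R).$$
For $l=0$ the bound is a constant $C$. The bound on $k_l$ holds for all $\zeta\in\mathbb C$.

*Proof.* By (17), the function
$$H_r(\epsilon)=e^{-\psi(\epsilon\mathbf w)/\epsilon^2+i\zeta s(\epsilon\mathbf w)}A_r\big(\epsilon\mathbf w,Z(\epsilon\mathbf w)/\epsilon\big)$$
is smooth at $\epsilon=0$. Define $k_l$ as the coefficient of $\epsilon^l$ in the formal Taylor series of $\sum_r\epsilon^rH_r(\epsilon)$. Each summand is invariant under $(\epsilon,\mathbf w)\mapsto(-\epsilon,-\mathbf w)$, which gives the parity. Each power of $\zeta$ comes with a power of $\epsilon$, which gives the degree.

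*Smooth case.* For $\varepsilon\mathbf w\in\Omega$ and $0\le\epsilon\le\varepsilon$, (17) and $\varepsilon|\zeta|\le1$ give
$$|H_r^{(l)}(\epsilon)|\le C_{r,l}(1+|\zeta|)^l(1+|\mathbf w|)^{C_{r,l}}e^{-c|\mathbf w|^2+C|\mathbf w|}.$$
At $\epsilon=0$ this holds for all $\mathbf w$ and $\zeta$. Taylor's formula gives the remainder estimate on $\Omega/\varepsilon$. For $l=0$, use $|A^R|\le Ce^{|Z|/\varepsilon}$.

*Analytic case.* For a small fixed $\rho_*$, the function $H_r$ is holomorphic on the disc
$$|\epsilon|\le\varrho:=\min(\rho_*/|\mathbf w|,\,2/|\zeta|).$$
On this disc, $\psi(\epsilon\mathbf w)/\epsilon^2$ differs from the quadratic part of $\psi$ at $\mathbf w$ by $O(\rho_*|\mathbf w|^2)$, and $|\zeta s(\epsilon\mathbf w)|\le C|\mathbf w|$. Hence $|H_r|\le\Gamma_r(0)e^{-c|\mathbf w|^2/2}$ there.

If $\rho_1$ is small, $\varepsilon\mathbf w\in\Omega$ implies $\varepsilon\le\varrho/2$. By Cauchy's estimates, both the $l$-th Taylor coefficient and $\varepsilon^{-l}$ times the remainder of order $l$ are bounded by
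$$2\,\Gamma_r(0)\,\varrho^{-l}e^{-c|\mathbf w|^2/2}\le\Gamma_r(0)\,C^{l+1}(l+|\zeta|^2)^{l/2}e^{-c|\mathbf w|^2/4}.$$
To expand $k$ to order $l$, expand $H_r$ to order $l-r$ for each $r<l$. The bounds for the terms with $l\le r<R$ decrease geometrically, because $Rh\le c_0$. So these terms contribute at most $\Gamma_l\varepsilon^l$.

*Outside $\Omega/\varepsilon$.* Here $k=0$ and $1\le C\varepsilon|\mathbf w|$. For $l'<l$ we get $\varepsilon^{l'}|k_{l'}|\le\varepsilon^l(C|\mathbf w|)^{l-l'}|k_{l'}|$. In both cases $|k_{l'}|\le\Gamma_{l'}e^{-c|\mathbf w|^2/4}$, and the spare Gaussian decay absorbs the power of $|\mathbf w|$. ∎

### Expansion of the product

For fixed $\theta_0$, the integration variables are $v_0,u,z_1,\dots,z_N,a_0,\dots,a_N$. Their total dimension is $(2n+1)(N+1)$. Rescaling them by $\varepsilon$ therefore cancels the prefactors $h^{-n-1/2}$ exactly.

The resulting integral is multilinear in the factors $k^{(0)},\dots,k^{(N)}$. Since every variable occurs in some factor, it is bounded by $C^{N+1}\prod_j\|k^{(j)}\|$.

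Assume $R\ge2M$. Expand $k^{(0)}$ to order $2M$. In the term containing $k^{(0)}_{l_0}$, expand $k^{(1)}$ to order $2M-l_0$, and continue in this way. The remainder terms are indexed by the tuples with $l_0+\dots+l_N=2M$, of which there are at most $2^{2M+N}$. At most $2M$ entries of a tuple are nonzero, so each remainder term is bounded by
$$C^{N+1}h^M\prod_{l_j>0}\Gamma_{l_j}\le C^{N+1}\Gamma_{2M}\,h^M .$$

The same count bounds the coefficients of the expansion. Those of odd order integrate to zero, by parity. Let $b_{\gamma,k}(\zeta)$ be the coefficient of $\varepsilon^{2k}$, integrated over $\theta_0\in[0,T^\#_\gamma)$. It is a polynomial of degree at most $2k$, given by Gaussian integrals along $\gamma$. We have proved that $|b_{\gamma,k}|\le e^{CT}\Gamma_{2k}$ and
$$I_\gamma=\operatorname{Hol}(\gamma)^pe^{i\zeta T}\Big(\sum_{k<M}h^kb_{\gamma,k}(\zeta)+O\big(e^{CT}\Gamma_{2M}h^M\big)\Big)+O\big(\eta\,T^2\lambda^{T/2\tau}\big).\tag{18}$$

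## 7. Proof of Theorem 1

**The sum over orbits.** In (18) we have $|e^{i\zeta T}|=e^{-\beta T}$ and $\lambda=Ce^{-\beta\tau/2}$, with all constants $C$ independent of $\beta$ and $M$. By the counting bound, we can fix $\beta$ once and for all so that the main terms and both errors are summable over $\gamma$.

Take $R=2(M+n+m)$ and put
$$\mathcal E_M(\zeta)=K_Mh^M(M+|\zeta|^2)^{M+n}.$$
For suitable admissible $K_M$ we have $\eta\le\mathcal E_M$, and (9) and (18) give
$$\Big|\mathcal R_+(\zeta)-\sum_{T_\gamma>0}\operatorname{Hol}(\gamma)^pe^{i\zeta T_\gamma}\sum_{k<M}h^kb_{\gamma,k}(\zeta)\Big|\le\mathcal E_M(\zeta).\tag{19}$$

**The Weyl term.** Let
$$\mathcal R_0(\zeta)=\int_{-\tau}^\tau\operatorname{Tr}W_s\,ds\equiv\int_{-\tau}^\tau\int_X\widetilde W_s(x,x)\,dx\,ds .$$
Since $\Sigma$ has no short periodic trajectory, $\Delta_s(x,x)\ge c(s^2+(f(x)-E)^2)$. By (4), we may restrict the integral to $|s|\le\rho_1$ and $|e|\le\rho_1$, where $e$ is now a normal coordinate to $\Sigma$.

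For each base point in $\Sigma$, the integrand has the form (16)–(17) in the variables $w=(s,e,a)$. Rescaling leaves the prefactor $h^{1-n}$. Lemma 9, integrated over $\Sigma$, gives polynomials $b_{0,k}$ with $|b_{0,k}|\le\Gamma_{2k}$ and
$$\Big|\mathcal R_0(\zeta)-\sum_{k<M+n-1}h^{k+1-n}b_{0,k}(\zeta)\Big|\le\mathcal E_M(\zeta).\tag{20}$$

**Removing the restrictions on $p$ and $\zeta$.** Suppose that $\operatorname{Im}\zeta=\beta$ but one of the other standing assumptions of Section 2 fails. Then $h(M+|\zeta|^2)\ge c_M>0$, and in the analytic case $c_M$ does not depend on $M$.

By (2), $|\mathcal R_+|+|\mathcal R_0|=O(h^{-n})$. Together with the coefficient bounds, this shows that each of the two terms on the left of (19) and of (20) is separately at most $\mathcal E_M$, for larger admissible $K_M$. So (19) and (20) hold on the whole line $\operatorname{Im}\zeta=\beta$, for all $M\ge1$ and all $p\ge p_0$.

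**Fourier inversion.** From the definition of $W_s$,
$$\mathcal R_+(\zeta)=\int\Theta(t-\tau)\,e^{i\zeta t}\operatorname{Tr}U_t\,dt,$$
$$\mathcal R_0(\zeta)=\int\big(1-\Theta(t-\tau)-\Theta(-t-\tau)\big)e^{i\zeta t}\operatorname{Tr}U_t\,dt .$$
Since $\operatorname{Tr}U_{-t}=\overline{\operatorname{Tr}U_t}$, the corresponding integral with weight $\Theta(-t-\tau)$ equals $\overline{\mathcal R_+(\bar\zeta)}$ on $\operatorname{Im}\zeta=-\beta$.

On every horizontal line we have $g(t)=\frac1{2\pi}\int\hat g(\zeta)e^{i\zeta t}d\zeta$. Therefore
$$\mathcal Z_p(g)=\frac1{2\pi}\int_{\operatorname{Im}\zeta=\beta}\hat g\,(\mathcal R_0+\mathcal R_+)\,d\zeta+\frac1{2\pi}\int_{\operatorname{Im}\zeta=-\beta}\hat g(\zeta)\,\overline{\mathcal R_+(\bar\zeta)}\,d\zeta .$$

For the closed orbit $\gamma^-$ with the same trajectory as $\gamma$ and period $-T_\gamma$, set $b_{\gamma^-,k}(\zeta)=\overline{b_{\gamma,k}(\bar\zeta)}$. Insert (19) and (20), and use
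$$\frac1{2\pi}\int\hat g(\zeta)\,b(\zeta)\,e^{i\zeta T}d\zeta=\big(b(-i\partial_t)g\big)(T).$$
The main terms sum absolutely to $S_M(g)$, and the errors give (1). ∎
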